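\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\rm\bf Remark}
\newtheorem{definition}[theorem]{\rm\bf Definition}
\newtheorem{example}[theorem]{\rm\bf Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Ob}{\mathcal{O}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\MA}{\mathcal{J}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\del}{\partial}
\newcommand{\dbar}{\bar\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Spiralling chains and the obstruction density \\ in three-dimensional CR geometry}
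\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the spiralling of chains, discovered by Fefferman in an example, is governed by the obstruction density $\Ob$, the coefficient of the logarithmic term in the complex Monge--Amp\`ere equation.
On any strictly pseudoconvex CR 3-manifold, small chains drift along a vector field built from $\Ob$.
If zero is a regular value of $\Ob$, then a chain spirals into a point if and only if the surface $\Ob=0$ is tangent to the contact distribution at that point.
For an open and dense set of convex domains in $\C^2$, some chain of the boundary spirals into a point or onto a closed Legendrian curve.
We also give a strictly convex polynomial domain with two boundary points that no chain connects.
In contrast, chains of three-dimensional Lagrangian contact structures never spiral into a point.
\end{abstract}

\maketitle
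\tableofcontents

\section{Introduction}

A strictly pseudoconvex CR structure on a 3-manifold $M$ is a contact distribution $\D\subset TM$ together with a complex structure $J$ on $\D$.
The main examples are the boundaries of strictly pseudoconvex domains in $\C^2$.
Replacing $J$ by a splitting of $\D$ into two line fields gives an LC (Lagrangian contact) structure, another real form of the same complex geometry.
Both structures carry a canonical family of curves, the chains, one in each direction transverse to $\D$, see \cite{Cartan,ChernMoser,Jac90}.
Chains are the geodesics of Kropina metrics.
This was shown by Cheng, Marugame, Matveev and Montgomery \cite{CMMM} for CR structures, and by Ma, Flood, Matveev and \v{Z}\'adn\'ik \cite{MFMZ} for integrable LC structures.

Two classical examples show that the analogy with Riemannian geodesics has limits.
Fefferman \cite{Fef} found chains of infinite length that spiral into the origin of the hypersurface $v=|z|^2+u|z|^8$.
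Burns and Shnider found a compact CR manifold, diffeomorphic to $S^1\times S^2$, with two points that no chain connects, see \cite{BS,Jac90}.
To our knowledge, there has been no criterion for spiralling, nor any indication whether it is exceptional or typical.
In this article we give such a criterion in dimension three, and we show that both phenomena occur on the boundaries of convex domains.
The contents are as follows.

The answer involves another object from Fefferman's paper.
The complex Monge--Amp\`ere equation on a strictly pseudoconvex domain has, in general, no solution that is smooth up to the boundary.
The obstruction is a local CR invariant $\Ob$.
In $\C^2$ it is also the boundary value of the logarithmic coefficient of the Bergman kernel, up to a constant \cite{Graham}.
We recall it in Section \ref{sec-prelim}, together with the Kropina description of chains.

A chain whose direction is close to $\D$ is nearly a small circle, say of radius $\eps$, and its centre and radius change slowly.
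In Theorem \ref{thm-drift} we compute this drift.
It vanishes up to order $\eps^7$ per turn, and at order $\eps^8$ it is the Hamiltonian flow of $\Ob\eps^6$ on the symplectization of $M$.
The method is averaging, as in the guiding centre theory of charged particles \cite{Kruskal}.
It was applied to sub-Riemannian geodesics, which drift along the Reeb field, in \cite{CHT}.
For chains, the long-time behaviour has been studied in symmetric cases such as \cite{CastroM}.
Our task is to find the first non-zero term for an arbitrary structure.
The symplectic form reduces it to one number, and the Chern--Moser normal form reduces that number to the pitch of a helix.

The criterion is Theorem \ref{thm-spiral}.
A chain can spiral into $p$ only if $\Ob$ and its derivatives along $\D$ vanish at $p$.
Conversely, if the zero set of $\Ob$ is a regular surface tangent to $\D$ at $p$, then some chain does spiral into $p$.
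It follows that Fefferman's spiral survives all small perturbations, and that spirals also occur at non-umbilical points.
There is a second kind of degeneration as well: each hyperbolic closed leaf of the characteristic foliation of $\{\Ob=0\}$ is the limit of a chain.

In Section \ref{sec-C2} we turn to compact hypersurfaces in $\C^2$.
For an open and dense set of them, a chain degenerates in one of these two ways if and only if $\Ob$ has a zero.
Such a zero exists on the boundary of every star-shaped domain.
Thus the behaviour found by Fefferman, or its version with a Legendrian circle as the limit, is the rule for convex domains, see Theorem \ref{thm-generic}.

The same section treats connectivity.
Nearby points are always joined by a chain \cite{Jac85,Koch}.
So are any two points of a compact connected CR manifold that has a pseudo-Einstein contact form of positive scalar curvature \cite{CMMM}; see \cite{CGMS,CGM} for related variational results.
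In Theorem \ref{thm-connect} we show that convexity does not suffice.
We know of no earlier counterexample on the 3-sphere.
Finally, in Section \ref{sec-LC}, we deduce from the chain equation of \cite{MFMZ} that chains of three-dimensional LC structures never spiral into a point.

\section{Chains and the obstruction density} \label{sec-prelim}

This section sets up the equations of chains, examines the homogeneous model and one of its perturbations, and introduces the vector field that will describe the drift.
Everything is $C^\infty$, and $M$ is not assumed to be embeddable.

\subsection{Chains as Kropina geodesics}

Fix a contact form $\theta$ such that $|\xi|^2=d\theta(\xi,J\xi)$ is positive on $\D$, and let $T$ be its Reeb field.
Let $X_1$, $X_2=JX_1$ be a local orthonormal frame of $\D$, and let $(\theta,e^1,e^2)$ be dual to $(T,X_1,X_2)$, so that $d\theta=e^1\wedge e^2$.
By \cite{CMMM}, the chains are the extremals transverse to $\D$ of the locally defined Kropina metric
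\begin{equation} \label{eq-F}
F(\xi)=\frac{|\xi-\theta(\xi)T|^2}{2\theta(\xi)}+\beta(\xi),
\qquad
\beta=\frac23\Big(i\omega_1{}^1-\frac i2\, d\log h_{1\bar1}-\frac14R\,\theta\Big).
\end{equation}
The expression for $\beta$ is Lee's \cite{Lee}.
Here $\omega_1{}^1$ and $R$ are the Tanaka--Webster connection form and scalar curvature, in an admissible coframe with $d\theta=ih_{1\bar1}\theta^1\wedge\theta^{\bar1}$.
The unparametrized chains depend only on the CR structure, and their equation depends smoothly on a finite jet of it.

We parametrize chains by $\theta(\dot\gamma)=1$ and write $\dot\gamma=T+a$, where $a=a_1X_1+a_2X_2$.
The phase space is then the total space of $\D$, with points $(x,a)$, and the Hilbert form of $F$ is
\begin{equation} \label{eq-lambda}
\lambda=a_1e^1+a_2e^2-\tfrac12|a|^2\theta+\beta .
\end{equation}
The Euler--Lagrange equations say that the vector field $X$ generating the chains spans the kernel of $d\lambda$.
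Evaluating $\iota_Xd\lambda=0$ on $X_1$, $X_2$ and $T$, we obtain
\begin{equation} \label{eq-chain}
\dot x=T+a,\qquad \dot a=\tfrac12|a|^2Ja+q(x,a),\qquad \frac{d}{dt}|a|^2=q_0(x,a),
\end{equation}
where $q$ and $q_0$ are polynomials in $a$ of degree at most two with smooth coefficients.
By the last equation, $|a|$ cannot blow up in finite time while $x$ stays in a compact set.
We call $\eps=1/|a|$ the \emph{size} of the chain at the given moment.

\subsection{The homogeneous model and rigid hypersurfaces} \label{sec-model}

Let $(z,u+iv)$ be coordinates on $\C^2$.
On a hypersurface $v=\Phi(z,\bar z)$, take $\theta=du+i(\Phi_{\bar z}d\bar z-\Phi_zdz)$ and put $h=\Phi_{z\bar z}$.
For $\theta^1=dz$ we have $h_{1\bar1}=2h$, $\omega_1{}^1=\del\log h$ and $R=-(\log h)_{z\bar z}/2h$.
Hence
\begin{equation} \label{eq-rigid}
\frac F2=\frac{h\,|dz|^2}{\theta}+\frac i6(\del-\dbar)\log h+\frac{(\log h)_{z\bar z}}{24h}\,\theta .
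\end{equation}
Up to a constant factor and an exact form, this is also the complexification of the LC formula in \cite[Section 6.2]{MFMZ}.

The homogeneous model is $\Phi=|z|^2$.
With $z=x_1+ix_2$, its contact form and frame are
\begin{equation*}
\theta_0=du+2(x_1dx_2-x_2dx_1),\qquad X_1=\tfrac12\del_{x_1}+x_2\del_u,\qquad X_2=\tfrac12\del_{x_2}-x_1\del_u .
\end{equation*}
Identifying $a$ with $a_1+ia_2$, the equations of chains are $\dot z=a/2$, $\dot u=1-\Im(\bar za)$ and $\dot a=\frac i2|a|^2a$.
We denote this vector field by $X^0$.
For $a\neq0$, it has the first integrals
\begin{equation} \label{eq-centre}
z_c=z+i\frac{a}{|a|^2},\qquad u_c=u+2\Im(\bar z_cz),\qquad \eps=\frac1{|a|} .
\end{equation}
So these chains are closed, and they lie over circles of radius $\eps$ in the $z$-plane.
Let $C$ be the orbit of $X^0$ with $z_c=0$, $u_c=0$ and $\eps=1$.
Its period is $4\pi$.

\begin{lemma} \label{lem-helix}
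For small $\mu$, the hypersurface $v=|z|^2+\mu|z|^8$ has a chain of the form $z=e^{i\psi}$, $u=m\psi$, with $m=-24\mu+O(\mu^2)$.
\end{lemma}

\begin{proof}
Let $\Phi$ depend only on $r=|z|^2$, let $\psi=\arg z$, and let a prime stand for $r\,d/dr$.
With $k=\Phi''$ we have $\theta=du+2\Phi'd\psi$ and $h=k/r$.
The Lagrangian \eqref{eq-rigid} does not depend on $\psi$ or $u$, and it is even in $\dot r$.
Hence a helix with constant $r$ and $u=m\psi$ is a chain exactly when the $r$-derivative of
\begin{equation*}
\tfrac12F(\del_\psi+m\del_u)=\frac{k}{m+2\Phi'}-\frac13\big((\log k)'-1\big)+\frac{(\log k)''}{24k}(m+2\Phi')
\end{equation*}
vanishes.
For $\Phi=r+\mu r^4$, this expression equals
\begin{equation*}
\frac12-\frac m{4r}+(6-16+12)\mu r^3+O(m^2+\mu^2).
\end{equation*}
Its derivative at $r=1$ is $m/4+6\mu+O(m^2+\mu^2)$, and the implicit function theorem gives the claim.
\end{proof}

\subsection{The obstruction density} \label{sec-obstruction}

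At any $p\in M$, the CR structure agrees to arbitrarily high order with a real-analytic one, which can be put in the normal form of Chern and Moser \cite{ChernMoser},
\begin{equation} \label{eq-CM}
v=|z|^2+\sum_{j,k\ge2}A_{jk}(u)z^j\bar z^k,\qquad A_{22}=A_{32}=A_{33}=0 .
\end{equation}
After a dilation, $\theta_p=du$.
We call such $(z,u)$ \emph{normal coordinates} at $p$.
Give $z$ weight one and $u$ weight two.
The sum in \eqref{eq-CM} is then $G_6+G_7+G_8+\cdots$, where $G_m$ has weight $m$.
The averages of $G_6$, $G_7$ and $G_8$ over the rotations $z\mapsto e^{i\psi}z$ are $0$, $0$ and $A_{44}(0)|z|^8$, respectively.
We set
\begin{equation} \label{eq-O}
\Ob(p)=-24A_{44}(0).
\end{equation}
The factor $-24$ only simplifies later formulas.

By Graham \cite{Graham}, $\Ob$ is well defined and smooth, and a change of $\theta$ to $e^f\theta$ multiplies it by $e^{-3f}$.
It has the following analytic meaning.
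A compact strictly pseudoconvex hypersurface $M\subset\C^2$ has a smooth defining function $\rho$, positive on the inside, such that
\begin{equation} \label{eq-MA}
\MA(\rho):=\rho^3\det\big(-\del_j\del_{\bar k}\log\rho\big)=1+O_\rho\,\rho^3
\end{equation}
with $O_\rho$ smooth \cite{Fef}.
The restriction of $O_\rho$ to $M$ is $\Ob$ times a nowhere vanishing function \cite{Graham}.

The \emph{drift field} $V$ on $M$ is defined by
\begin{equation} \label{eq-V}
\theta(V)=\Ob,\qquad 3\,\iota_Vd\theta=d\Ob-(T\Ob)\,\theta .
\end{equation}
Where $\Ob\ne0$, it is a multiple of the Reeb field of the canonical contact form $\Ob^{1/3}\theta$.
Recall that the characteristic foliation of a surface $\Sigma\subset M$ is the singular foliation tangent to $T\Sigma\cap\D$.

\begin{lemma} \label{lem-V}
The field $V$ vanishes at $p$ if and only if $\Ob(p)=0$ and $d\Ob$ vanishes on $\D_p$.
On the surface $\Sigma=\{\Ob=0,\ d\Ob\neq0\}$, it generates the characteristic foliation.
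A closed leaf of this foliation is hyperbolic if and only if the mean value of $T\Ob$ over it, as a periodic orbit of $V$, is non-zero.
\end{lemma}

\begin{proof}
The first claim is clear from \eqref{eq-V}.
Inserting $V$ in the second equation of \eqref{eq-V} gives $V\Ob=\Ob\,T\Ob$.
So along $\Sigma$ the field $V$ is tangent to both $\Sigma$ and $\D$, which gives the second claim.

Next, $\mathcal L_V\theta=\frac43d\Ob-\frac13(T\Ob)\theta$, and therefore $\mathcal L_V(\theta\wedge d\theta)=\frac23(T\Ob)\,\theta\wedge d\theta$.
At points of $\Sigma$ we also have $\mathcal L_Vd\Ob=(T\Ob)\,d\Ob$.
Hence the divergence of $V|_\Sigma$ with respect to the area form $\theta\wedge d\theta/d\Ob$ is $-\frac13T\Ob$.
The multiplier of a periodic orbit on a surface is the exponential of the integral of the divergence, which proves the last claim.
\end{proof}

\section{The drift of small chains} \label{sec-drift}

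Here we describe chains in the limit $\eps\to0$.
We first remove the fast rotation by averaging.
We then show that the leading term of the remaining motion is determined by a single function, and we compute this function in normal coordinates.
All estimates are uniform over a fixed relatively compact open subset of $M$.

\subsection{Averaging}

Write $a=\eps^{-1}e$, where $e=\cos\ph\,X_1+\sin\ph\,X_2$ belongs to the unit circle bundle $S\D$.
We add a boundary to the phase space by passing to $N=S\D\times[0,1)$, with $\eps$ as the last coordinate.
Let $\V$ be the space of smooth vector fields on $N$ tangent to the boundary $\eps=0$.
It is generated by $\eps\del_\eps$ and the vector fields on $S\D$, and $[\eps^i\V,\eps^j\V]\subset\eps^{i+j}\V$.
By \eqref{eq-chain}, the rescaled field $Z=2\eps^2X$ extends smoothly to $N$ and satisfies
\begin{equation*}
Zx=2\eps e+2\eps^2T,\qquad Z\ph=1+O(\eps),\qquad Z\log\eps=O(\eps^2).
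\end{equation*}
Thus $Z\in\del_\ph+\eps\V$, where $\del_\ph$ generates the circle action on $S\D$.

\begin{lemma} \label{lem-average}
Near the boundary of $N$, there is a change of coordinates $(x,\ph,\eps)\mapsto(\hat x,\hat\ph,\hat\eps)$ for which $\hat x-x$, $\hat\ph-\ph$ and $\log(\hat\eps/\eps)$ are smooth and $O(\eps)$, and
\begin{equation} \label{eq-averaged}
Z\hat x=\sum_{k=1}^8\hat\eps^kV_k(\hat x)+O(\hat\eps^9),\qquad
Z\log\hat\eps=\sum_{k=1}^8\hat\eps^kf_k(\hat x)+O(\hat\eps^9),
\end{equation}
with vector fields $V_k$ and functions $f_k$ on $M$.
\end{lemma}

\begin{proof}
Suppose that $Z\in\bar Z+\eps^jB+\eps^{j+1}\V$ for some $j\geq1$, where $\bar Z\in\del_\ph+\eps\V$ is invariant under the circle action and $B\in\V$ commutes with $\eps\del_\eps$.
This holds for $j=1$, with $\bar Z=\del_\ph$.
Let $\bar B$ be the average of $B$ over the circle action.
Choose $A\in\V$ with $[\del_\ph,A]=B-\bar B$.
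The pullback of $Z$ by the time-one flow of $\eps^jA$ lies in
\begin{equation*}
Z+[\eps^jA,Z]+\eps^{j+1}\V=\bar Z+\eps^j\bar B+\eps^{j+1}\V .
\end{equation*}
After eight such steps, $Z$ is invariant modulo $\eps^9\V$.
Its invariant part projects to $M\times[0,1)$, and this gives \eqref{eq-averaged}.
\end{proof}

\subsection{The return map}

Put $Y_k=V_k+f_k\,\eps\del_\eps$.
A local frame of $\D$ determines the section $S=\{\ph=0\}$ of the flow, with the original coordinates $(x,\eps)$.
Let $\Psi(x,\eps)=(x',\eps')$ be the first return map to $S$.
It is defined for small $\eps$ and is smooth up to the boundary.

\begin{lemma} \label{lem-return}
Let $1\le k\le 8$ and suppose that $Y_j=0$ for all $j<k$.
Then, in local coordinates on $M$,
\begin{equation} \label{eq-return}
x'-x=2\pi\eps^kV_k(x)+O(\eps^{k+1}),\qquad \log(\eps'/\eps)=2\pi\eps^kf_k(x)+O(\eps^{k+1}).
\end{equation}
If $k\neq2$, then $Y_k$ is determined by the function $g=\theta(V_k)$ through
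\begin{equation} \label{eq-ham}
f_k=-\frac{Tg}{k-2},\qquad \iota_{V_k}d\theta=\frac2{k-2}\big(dg-(Tg)\,\theta\big).
\end{equation}
\end{lemma}

\begin{proof}
The return time for $Z$ is $2\pi+O(\eps)$.
So \eqref{eq-averaged} gives \eqref{eq-return} with the increments of $(\hat x,\log\hat\eps)$ on the left.
On $S$, the functions $\hat x-x$ and $\log(\hat\eps/\eps)$ are $\eps$ times smooth functions.
Their increments are therefore $O(\eps)$ times those of $(x,\log\eps)$, and \eqref{eq-return} follows.
Since both sides are smooth, the remainders are $\eps^{k+1}$ times smooth functions.

As $Z$ spans the kernel of the closed form $d\lambda$, the map $\Psi$ preserves $d\lambda|_S$.
By \eqref{eq-lambda},
\begin{equation*}
d\lambda|_S=\omega+d(\eps^{-1}e^1)+d\beta,\qquad
\omega=d\Big(-\frac{\theta}{2\eps^2}\Big)=\frac1{\eps^2}\Big(\frac{d\eps}\eps\wedge\theta-\frac12d\theta\Big).
\end{equation*}
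Expand forms in the coframe $\theta,e^1,e^2,d\eps/\eps$.
Then \eqref{eq-return} gives
\begin{equation*}
0=\Psi^*(d\lambda|_S)-d\lambda|_S=2\pi\,\mathcal L_{\eps^kY_k}\omega+O(\eps^{k-1}).
\end{equation*}
The Lie derivative is homogeneous of degree $k-2$ in $\eps$, so it vanishes.
Thus the 1-form
\begin{equation*}
\alpha=\iota_{\eps^kY_k}\omega=\eps^{k-2}\Big(f_k\theta-g\,\frac{d\eps}\eps-\frac12\iota_{V_k}d\theta\Big)
\end{equation*}
is closed.
By its homogeneity, $(k-2)\alpha=d\big(\alpha(\eps\del_\eps)\big)=-d(\eps^{k-2}g)$.
Comparing components gives \eqref{eq-ham}.
\end{proof}

\subsection{The leading term}

We next perturb the closed orbit $C$ of the model.
For a function $G(z,\bar z,u)$ and small $\mu$, regard $v=|z|^2+\mu G$ as a CR structure on the $(z,u)$-space.
Parametrize its chains by $\theta_0(\dot\gamma)=1$, and describe their directions by the coordinate $a$ of the model.
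Near $C$ they are then generated by a vector field $X^0+\mu X'[G]+O(\mu^2)$, where $X'[G]$ is linear in $G$.
With $u_c$ as in \eqref{eq-centre}, put
\begin{equation*}
I(G)=\oint_C X'[G]\,u_c\;dt .
\end{equation*}
We use the following consequence of $X^0u_c=0$.
Let $B$ be a vector field whose $C^1$-norm near $C$ is $O(\nu)$.
Follow an orbit of $X^0+B$, starting at distance $O(\nu)$ from $C$, for a time $4\pi+O(\nu)$.
Then the increment of $u_c$ is
\begin{equation} \label{eq-melnikov}
\oint_C B\,u_c\;dt+O(\nu^2).
\end{equation}

\begin{lemma} \label{lem-I}
For the terms of the normal form \eqref{eq-CM} at $p$, we have $I(G_6)=I(G_7)=0$ and $I(G_8)=2\pi\,\Ob(p)$.
\end{lemma}

\begin{proof}
The rotations of $z$ preserve the model, the orbit $C$ and the function $u_c$.
So $I(G)$ depends only on the rotation average of $G$, and it remains to compute $I(|z|^8)$.
After one turn along the helix of Lemma \ref{lem-helix}, the coordinates $z$ and $a$ return to their initial values, while $u$ increases by $2\pi m$.
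Hence $u_c$ increases by $2\pi m$.
By \eqref{eq-melnikov}, $I(|z|^8)=-48\pi$, and \eqref{eq-O} gives the claim.
\end{proof}

\begin{theorem} \label{thm-drift}
Let $M$ be a strictly pseudoconvex CR 3-manifold with a contact form $\theta$.
Along chains of small size parametrized by $\theta(\dot\gamma)=1$, the centre $\hat x=x+O(\eps)$ and the corrected size $\hat\eps=\eps+O(\eps^2)$ of Lemma \ref{lem-average} satisfy
\begin{equation} \label{eq-drift}
\frac{d\hat x}{dt}=\frac12\hat\eps^6\,V(\hat x)+O(\hat\eps^7),\qquad
\frac{d\log\hat\eps}{dt}=-\frac1{12}\hat\eps^6\,T\Ob(\hat x)+O(\hat\eps^7),
\end{equation}
where $V$ is the drift field \eqref{eq-V}.
The remainders are uniform over compact subsets of $M$.
\end{theorem}

\begin{proof}
We show that $Y_1=\dots=Y_7=0$ and $\theta(V_8)=\Ob$.
Then \eqref{eq-ham} gives $V_8=V$ and $f_8=-\frac16T\Ob$, and \eqref{eq-drift} follows from \eqref{eq-averaged} and $Z=2\eps^2X$.

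Fix $p\in M$ and normal coordinates at $p$.
Choose the frame that defines $S$ so that $X_1(p)=\frac12\del_{x_1}$.
Pull back the CR structure, the form $\delta^{-2}\theta$ and the frame $\delta X_j$ by the dilation $(z,u)\mapsto(\delta z,\delta^2u)$.
We obtain a family which is smooth in $\delta$ on bounded sets and is the model for $\delta=0$.
Sizes are divided by $\delta$.
Up to $O(\delta^7)$, the rescaled CR structure is that of $v=|z|^2+\delta^4G_6+\delta^5G_7+\delta^6G_8$.
So its chains near $C$ are generated by
\begin{equation*}
X^0+\delta^4X'[G_6]+\delta^5X'[G_7]+\delta^6X'[G_8]+O(\delta^7).
\end{equation*}

The section $S$ becomes a hypersurface $S^\delta$ in the phase space of the model.
It is parametrized by the rescaled $(z,u,\eps)$, smoothly in $\delta$, and $S^0$ is given by $a=1/\eps$.
Since $S^0$ meets $C$ transversally, $S^\delta$ meets $C$ in a nearby point $n_\delta$.
The rescaled chain through $n_\delta$ returns to $S^\delta$ after a time $4\pi+O(\delta^4)$, at a point $n'_\delta=n_\delta+O(\delta^4)$.
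By \eqref{eq-melnikov} and Lemma \ref{lem-I},
\begin{equation} \label{eq-du1}
u_c(n'_\delta)-u_c(n_\delta)=2\pi\delta^6\,\Ob(p)+O(\delta^7).
\end{equation}

Before rescaling, $n_\delta$ is a point $(x,\eps)\in S$ with $x=p+O(\delta)$ and $\eps=\delta+O(\delta^2)$, and $n'_\delta$ is its image under $\Psi$.
The estimate $n'_\delta-n_\delta=O(\delta^4)$ shows that $x'-x$ and $\log(\eps'/\eps)$ are $O(\delta^4)$.
Since $p$ is arbitrary, \eqref{eq-return} gives successively $Y_1=Y_2=Y_3=0$.

Now let $4\le k\le8$, and assume that $Y_j=0$ for $j<k$.
By \eqref{eq-return} and $\theta_p=du$, the increments of the rescaled coordinates from $n_\delta$ to $n'_\delta$ are
\begin{equation*}
\Delta z=O(\delta^{k-1}),\qquad \Delta\eps=O(\delta^k),\qquad \Delta u=2\pi\delta^{k-2}\,\theta(V_k)(p)+O(\delta^{k-1}).
\end{equation*}
On $S^\delta$, the function $u_c$ is smooth in $(z,u,\eps,\delta)$, and $\del u_c/\del u=1+O(\delta)$ by \eqref{eq-centre}.
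Therefore
\begin{equation} \label{eq-du2}
u_c(n'_\delta)-u_c(n_\delta)=2\pi\delta^{k-2}\,\theta(V_k)(p)+O(\delta^{k-1}).
\end{equation}
Compare \eqref{eq-du1} with \eqref{eq-du2}.
For $k<8$ we get $\theta(V_k)=0$ at every point, so $Y_k=0$ by \eqref{eq-ham}, and the induction continues.
For $k=8$ we get $\theta(V_8)=\Ob$.
\end{proof}

\section{Spirals} \label{sec-spirals}

We now apply the drift equations over infinite times.
We first restrict the possible limits of a chain and then construct chains with prescribed limits.
The two parts are combined in Theorem \ref{thm-spiral}.

\subsection{Collapsing chains}

By the observation following \eqref{eq-chain}, a relatively compact end of a maximal chain has an unbounded parameter interval.
It therefore has infinite length.

\begin{definition}
A \emph{half-chain} is a relatively compact part of a chain, defined for $t\to+\infty$ (forward) or for $t\to-\infty$ (backward).
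It \emph{collapses} if its limit set contains no arc transverse to $\D$.
If the limit set is a single point $p$, the half-chain \emph{spirals into} $p$, and $p$ is called a \emph{spiral point}.
\end{definition}

In the slow time $s$ defined by $ds=\frac12\hat\eps^6dt$, the equations \eqref{eq-drift} read
\begin{equation} \label{eq-slow}
\frac{d\hat x}{ds}=V(\hat x)+O(\hat\eps),\qquad \frac{d\log\hat\eps}{ds}=-\frac16T\Ob(\hat x)+O(\hat\eps).
\end{equation}
In the proofs we treat forward half-chains.
For backward ones, replace $s$ by $-s$.

\begin{prop} \label{prop-necessary}
The size of a collapsing half-chain tends to zero, and its limit set is a $V$-invariant subset of $\{\Ob=0\}$.
\end{prop}

\begin{proof}
Let $K$ be the limit set.
If $|a|$ were bounded along a sequence of times $t_j\to\infty$, the lifted chain would have a limit point in the phase space.
The chain through that point would contain a transverse arc lying in $K$.
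Hence $\eps\to0$, and $K$ is also the limit set of $\hat x$.

Since $\log\hat\eps\to-\infty$ with bounded $s$-derivative, the slow time tends to infinity.
Let $y\in K$ and $\hat x(s_j)\to y$ with $s_j\to\infty$.
By \eqref{eq-slow}, the curves $s\mapsto\hat x(s_j+s)$ converge locally uniformly to the orbit of $V$ through $y$.
So this orbit lies in $K$.
It cannot be transverse to $\D$ at $y$, and thus $\Ob(y)=\theta(V)(y)=0$.
\end{proof}

\subsection{Existence}

The remainders in \eqref{eq-slow} oscillate rapidly, and we use nothing but their size.
The argument is Wa\.zewski's topological method, cf. \cite[Chapter X]{Hartman}.

\begin{prop} \label{prop-exist}
Let $K$ be a zero or a periodic orbit of $V$ over which the mean value of $T\Ob$ is positive, respectively negative.
Then $K$ is the limit set of a forward, respectively backward, half-chain.
\end{prop}

\begin{proof}
Let $6\kappa>0$ be the mean value.
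If $K$ is a point, take coordinates $y\in\R^3$ centred at $K$.
If $K$ is periodic, take Floquet coordinates $(\vartheta,y)$ with $y\in\R^2$, on a tubular neighbourhood of $K$ or on its double cover.
In either case, the flow of $V$ is
\begin{equation*}
\frac{dy}{ds}=Ly+O(|y|^2),\qquad \frac{d\vartheta}{ds}=1+O(|y|),
\end{equation*}
with a constant matrix $L$; the second equation is absent for a point.
Let $b(\vartheta)$ be a periodic function with $b'=\frac16T\Ob-\kappa$ along $K$, and let $b=0$ for a point.
Evaluate these functions at $\hat x$ and put $r=\hat\eps e^{b}$.
Along chains, \eqref{eq-slow} gives
\begin{equation*}
\frac{dy}{ds}=Ly+O(|y|^2+r),\qquad \frac{d\log r}{ds}=-\kappa+O(|y|+r).
\end{equation*}

Choose $\nu\in(0,1)$ such that $L'=L+\nu\kappa$ has no eigenvalue on the imaginary axis.
For $\zeta=r^{-\nu}y$ in a bounded set,
\begin{equation*}
\frac{d\zeta}{ds}=L'\zeta+O(r^\nu+r^{1-\nu}).
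\end{equation*}
Split $\zeta=\zeta_++\zeta_-$ along the unstable and the stable subspace of $L'$.
Choose Euclidean norms with $\pm\langle L'\zeta_\pm,\zeta_\pm\rangle\ge c|\zeta_\pm|^2$ for some $c>0$.
Consider the region
\begin{equation*}
Q=\{|\zeta_+|\le1,\ |\zeta_-|\le1,\ 0<r\le r_0\}
\end{equation*}
of the phase space.
If $r_0$ is small, then $d\log r/ds$ lies between $-2\kappa$ and $-\kappa/2$ in $Q$.
Moreover, $|\zeta_-|$ strictly decreases where $|\zeta_-|=1$, and $|\zeta_+|$ strictly increases where $|\zeta_+|=1$.
So an orbit can leave $Q$ only through the face $|\zeta_+|=1$, and it does so transversally.

Take the ball $|\zeta_+|\le1$ with $\zeta_-=0$, $r=r_0$ and fixed values of $\vartheta$ and $\hat\ph$.
If all orbits starting in it left $Q$, the value of $\zeta_+$ at the exit point would define a continuous retraction of the ball onto its boundary.
Hence some orbit stays in $Q$ for all $s\ge0$.
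(If $L'$ has no unstable subspace, every orbit stays.)
Along this orbit, $r\to0$, $|y|=O(r^\nu)$, and $\vartheta\to\infty$ in the periodic case.
Also $t\to\infty$, as $dt=2\hat\eps^{-6}ds$.
Since $x-\hat x=O(\eps)$, the limit set of the chain is $K$.
\end{proof}

\begin{theorem} \label{thm-spiral}
Let $M$ be a strictly pseudoconvex CR 3-manifold with obstruction density $\Ob$, and let $p\in M$.
\begin{enumerate}[(a)]
\item If $p$ is a spiral point, then $\Ob(p)=0$ and $d\Ob$ vanishes on $\D_p$.
\item If $\Ob(p)=0$ and $\ker d\Ob_p=\D_p$, then $p$ is a spiral point.
Every half-chain spiralling into $p$ is forward if $T\Ob(p)>0$ and backward if $T\Ob(p)<0$, and its size satisfies
\begin{equation*}
\eps(t)\sim\big(\tfrac12\,T\Ob(p)\,t\big)^{-1/6}.
\end{equation*}
\item Every hyperbolic closed leaf of the characteristic foliation of $\{\Ob=0,\ d\Ob\ne0\}$ is the limit set of a collapsing half-chain.
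\end{enumerate}
In particular, if zero is a regular value of $\Ob$, the spiral points are exactly the points where the surface $\{\Ob=0\}$ is tangent to $\D$.
Each compact component of this surface other than a torus contains one.
\end{theorem}

\begin{proof}
A spiral point is a zero of $V$ by Proposition \ref{prop-necessary}, so (a) follows from Lemma \ref{lem-V}.

Under the assumptions of (b), we have $V(p)=0$ and $T\Ob(p)\ne0$, so Proposition \ref{prop-exist} applies.
For any half-chain spiralling into $p$, the equations \eqref{eq-drift} give $d(\hat\eps^{-6})/dt\to\frac12T\Ob(p)$.
This determines both the sign of $t$ and the asymptotics.

Part (c) follows from Lemma \ref{lem-V} and Proposition \ref{prop-exist}, since a closed leaf is Legendrian.
Finally, a compact component of a regular zero set is a closed orientable surface to which $V$ is tangent.
Unless it is a torus, $V$ has a zero on it.
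\end{proof}

We call a spiral point \emph{non-degenerate} if $T\Ob(p)\neq0$ and the map $(\Ob,X_1\Ob,X_2\Ob)$ has an invertible differential at $p$.
By Theorem \ref{thm-spiral}(b), such a point persists under all $C^\infty$-small perturbations of the CR structure.

\begin{example}
For real $c$, consider the hypersurface
\begin{equation*}
v=|z|^2+2c\Re(z^4\bar z^2)+u|z|^8 .
\end{equation*}
Take a contact form which equals $du$ along the axis $z=0$ and is invariant under the rotations of $z$ that preserve the hypersurface.
Translations in $u$ preserve the normal form, so $\Ob=-24u$ on the axis.
By the symmetry $z\mapsto-z$, the differential of $\Ob$ vanishes on $\D$ at the origin.
Hence the origin is a spiral point for every $c$, although it is umbilical only for $c=0$.

The case $c=0$ is Fefferman's example.
There $\Ob=-24u+c'|z|^2$ for some constant $c'$, up to terms of higher order.
The linear parts of $X_1\Ob$ and $X_2\Ob$ are $c'x_1-24x_2$ and $24x_1+c'x_2$.
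So Fefferman's spiral point is non-degenerate, and it owes nothing to the symmetry of the example.
\end{example}

\begin{remark}
Theorem \ref{thm-spiral} leaves undecided only the points where both $\Ob$ and $d\Ob$ vanish.
As we show next, a generic hypersurface in $\C^2$ has no such points.
\end{remark}

\section{Compact hypersurfaces in \texorpdfstring{$\C^2$}{C2}} \label{sec-C2}

In this section, $M$ is a compact connected strictly pseudoconvex hypersurface in $\C^2$.
The space of such hypersurfaces carries the $C^\infty$ topology.
We normalize contact forms by the Euclidean metric, so that $\theta$ depends only on the 1-jet of $M$.

\subsection{Zeros of the obstruction density}

The following identity is known, cf. \cite{CE,HMM}.
We include a short proof.

\begin{prop} \label{prop-zero}
Let $\rho$ be as in \eqref{eq-MA}, and let $W$ be a holomorphic vector field defined near $M$.
Then
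\begin{equation*}
\int_M O_\rho\,(W\rho)\,\frac{dS}{|\nabla\rho|}=0 .
\end{equation*}
In particular, if $\Re W$ is transverse to $M$, then $\Ob$ has a zero.
\end{prop}

\begin{proof}
On an inner collar of $M$, put $\alpha=\del\log\rho$, $\Theta=d\alpha=\dbar\alpha$ and $f=\alpha(W)$.
Let $g$ be the holomorphic divergence of $W$.
By \eqref{eq-MA}, the form $\Theta^2$ is a non-zero constant times $\MA\rho^{-3}\,d\mathrm{vol}$.
Hence
\begin{equation*}
d(\iota_W\Theta^2)=(W\log\MA-3f+g)\,\Theta^2 .
\end{equation*}
Since $W$ is holomorphic, $\iota_W\Theta=-\dbar f$.
Contracting $\alpha\wedge\Theta^2=0$ with $W$ gives $f\Theta^2=2\,\dbar f\wedge\alpha\wedge\Theta$, and so $d(f\alpha\wedge\Theta)=\frac32f\Theta^2$.
Also $d(g\alpha\wedge\Theta)=g\Theta^2$.
Altogether,
\begin{equation*}
(W\log\MA)\,\Theta^2=d\chi,\qquad \chi=\iota_W\Theta^2+(2f-g)\,\alpha\wedge\Theta ,
\end{equation*}
and $\rho^3\chi$ is smooth up to $M$.

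Integrate over $\{\delta<\rho<\delta_0\}$.
By Stokes' theorem, the result is $\delta^{-3}$ times a smooth function of $\delta$, so its expansion has no logarithmic term.
On the other hand, the integrand is a non-zero constant times $(3\,O_\rho\,W\rho/\rho+O(1))\,d\mathrm{vol}$.
So the coefficient of $\log\delta$ is a non-zero multiple of the integral in the statement.
The last claim follows by taking real parts.
\end{proof}

To move the zero set of $\Ob$, we need to know how $\Ob$ depends on the highest derivatives of $M$.

\begin{lemma} \label{lem-perturb}
The value of $\Ob$ at a point is a smooth function of the 8-jet of the hypersurface.
Let $\rho$ be any defining function of $M$, and let $M'=\{\rho=\tau\sigma^8\}$ for smooth real functions $\tau$ and $\sigma$.
Then, at the points of $M$ where $\sigma=0$,
\begin{equation} \label{eq-perturb}
\Ob_{M'}=\Ob_M+b\,\tau\,\big((X_1\sigma)^2+(X_2\sigma)^2\big)^4 ,
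\end{equation}
where $b$ is a smooth nowhere vanishing function on $M$ that depends only on $\rho$.
\end{lemma}

\begin{proof}
The Chern--Moser normalization is carried out weight by weight, by algebraic operations on the Taylor coefficients, and $A_{44}(0)$ involves only weights up to eight.
This gives the first claim.

Let $p\in M$ with $\sigma(p)=0$.
Take holomorphic coordinates at $p$ in which $M$ is in normal form up to weight eight and $\theta_p=du$.
In these coordinates, the equation of $M'$ differs from that of $M$ by
\begin{equation*}
\frac{\tau(p)}{\rho_v(p)}\big(\sigma_z(p)z+\sigma_{\bar z}(p)\bar z\big)^8
\end{equation*}
and by terms of higher weight.
The normalization in weight eight is a linear projection onto the normal terms.
It commutes with the rotations of $z$ and fixes $|z|^8$.
Hence $A_{44}(0)$ changes by $70\,\tau(p)|\sigma_z(p)|^8/\rho_v(p)$.
Finally, $|\sigma_z|^2=(X_1\sigma)^2+(X_2\sigma)^2$ at $p$, and $\rho_v(p)$ is a constant times the ratio of $i\del\rho|_{TM}$ to $\theta$ at $p$.
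\end{proof}

Write the hypersurfaces near $M$ as normal graphs of functions on $M$.
By Lemma \ref{lem-perturb}, the linearization $\mathcal P$ of $\Ob$ is a differential operator of order eight.
Its principal symbol is non-zero on every covector that does not annihilate $\D$.
Solving the non-characteristic Cauchy problem formally, we see that any finite jet of $\mathcal Pg$ at a point can be prescribed by a function $g$ whose 7-jet vanishes there.

\subsection{Generic hypersurfaces}

\begin{theorem} \label{thm-generic}
In the space of compact connected strictly pseudoconvex hypersurfaces in $\C^2$, there is an open and dense subset $\mathcal U$ such that, for $M\in\mathcal U$, the following are equivalent:
\begin{enumerate}[(a)]
\item some half-chain of $M$ collapses;
\item the limit set of some half-chain of $M$ is a point or a closed Legendrian curve;
\item the obstruction density of $M$ has a zero.
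\end{enumerate}
These conditions hold for every $M\in\mathcal U$ that bounds a convex domain or, more generally, is transverse to the rays from some point.
Moreover, every neighbourhood of the unit sphere contains a non-empty open set of hypersurfaces with a spiral point.
\end{theorem}

\begin{proof}
Let $\mathcal U$ consist of those $M$ for which zero is a regular value of $\Ob$ and the surface $\Sigma=\{\Ob=0\}$ has one of three properties:
it is empty, it contains a non-degenerate spiral point, or its characteristic foliation has a hyperbolic closed leaf.
These conditions are open.
For $M\in\mathcal U$, Theorem \ref{thm-spiral} shows that (c) implies (b).
Clearly (b) implies (a), and (a) implies (c) by Proposition \ref{prop-necessary}.
If $M$ is transverse to the rays from a point, then (c) follows from Proposition \ref{prop-zero}, applied to the Euler field centred at that point.

We show that $\mathcal U$ is dense.
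By the remark following Lemma \ref{lem-perturb}, the conditions
\begin{equation*}
\Ob=0,\ d\Ob=0,\qquad\text{respectively}\qquad \Ob=X_1\Ob=X_2\Ob=0,
\end{equation*}
define submanifolds of codimension four, respectively three, in the space of 9-jets of hypersurfaces.
By Thom's transversality theorem, we may assume after a small perturbation that zero is a regular value of $\Ob$ and that all tangencies of $\Sigma$ with $\D$ are non-degenerate spiral points.
If $\Sigma$ is empty or has a tangency, then $M\in\mathcal U$.

Otherwise, let $\Sigma_0$ be a component of $\Sigma$.
Its characteristic foliation is non-singular.
By Giroux \cite{Giroux}, see also \cite[Section 4.6]{Geiges}, $\Sigma_0$ can be approximated in the $C^\infty$ topology by surfaces $\Sigma'\subset M$ whose characteristic foliations are Morse--Smale.
These foliations are still non-singular, so they have hyperbolic closed leaves.

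Choose functions $\sigma$ near $\Sigma_0$ in $\C^2$ whose zero sets in $M$ are the surfaces $\Sigma'$, and which converge to a fixed extension of $\Ob$ as $\Sigma'\to\Sigma_0$.
Then $(X_1\sigma)^2+(X_2\sigma)^2$ is bounded away from zero on $\Sigma'$.
Define $\tau$ on $\Sigma'$ so that the right-hand side of \eqref{eq-perturb} vanishes.
As $\Sigma'\to\Sigma_0$, the restriction of $\Ob$ to $\Sigma'$ tends to zero with all its derivatives.
So $\tau$ has an extension, supported in a fixed small neighbourhood of $\Sigma_0$, that tends to zero in $C^\infty$.

The hypersurface $M'=\{\rho=\tau\sigma^8\}$ is then close to $M$, and zero is a regular value of $\Ob_{M'}$.
It contains $\Sigma'$ and has the same contact planes as $M$ along $\Sigma'$.
By \eqref{eq-perturb}, $\Ob_{M'}$ vanishes on $\Sigma'$.
Thus $M'\in\mathcal U$.

For the last claim, take normal coordinates at a point $p$ of the unit sphere.
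Choose a function $g$ on the sphere such that $\mathcal Pg$ has the same 2-jet at $p$ as the coordinate $u$.
Then $(\mathcal Pg,X_1\mathcal Pg,X_2\mathcal Pg)$ has a non-degenerate zero at $p$, and $T\mathcal Pg(p)\ne0$.
On the graph of $\mu g$, we have $\Ob/\mu\to\mathcal Pg$ in $C^\infty$ as $\mu\to0$.
So this graph has a non-degenerate spiral point for all small $\mu\neq0$, and so do all hypersurfaces close enough to it.
\end{proof}

\subsection{Connectivity}

The second classical phenomenon also occurs on convex domains.
Here the explicit Kropina metric \eqref{eq-rigid} is all we need.

\begin{theorem} \label{thm-connect}
The domain
\begin{equation*}
\Omega=\big\{(z,w)\in\C^2:\ |w|^2+|z|^2-2|z|^4+3|z|^6<1\big\}
\end{equation*}
is strictly convex.
There is a neighbourhood of the circle $\del\Omega\cap\{z=0\}$ that no chain through a point of the circle $\del\Omega\cap\{w=0\}$ enters.
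Strictly convex domains with the same property exist arbitrarily close to the ball in the $C^3$ topology.
\end{theorem}

\begin{proof}
For $G(r)=r^2-2r^4+3r^6$, both $G''=2-24r^2+90r^4$ and $G'/r=2-8r^2+18r^4$ are positive.
So the defining function of $\Omega$ has a positive definite Hessian.

Put $D(z)=1-G(|z|)$, so that $|w|^2=D$ on $\del\Omega$.
Where $w\ne0$, the substitution $w=e^{i(u+iv)}$ turns $\del\Omega$ into the hypersurface $v=\Phi=-\frac12\log D$.
The Lagrangian \eqref{eq-rigid} does not depend on $u$.
Hence, as long as $w\neq0$, the momentum
\begin{equation} \label{eq-P}
P=-\frac{h\,|\dot z|^2}{\theta(\dot\gamma)^2}+c(z),\qquad c=\frac{(\log h)_{z\bar z}}{24h},
\end{equation}
is constant along a chain $\gamma$.
It does not depend on the parametrization, and $P\le c(z)$.
Near $z=0$, we have $\Phi=\frac12|z|^2-\frac34|z|^4+\cdots$ and $h=\frac12-3|z|^2+\cdots$.
So $c(0)=-\frac12$.

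We compute the limit of $P$ when $\gamma$ reaches a point with $w=0$.
We have $h=k/2D^2$, where $k=|D_z|^2-DD_{z\bar z}$ is smooth and positive near $\{D=0\}$.
Thus $\log h-4\Phi$ is smooth there, and $c\to\frac16$.
Next,
\begin{equation*}
D\,\theta(\dot\gamma)=\Im(\bar w\dot w)-\Im(D_z\dot z),\qquad \Re(D_z\dot z)=\Re(\bar w\dot w).
\end{equation*}
The form $D\theta$ extends to a contact form on the whole of $\del\Omega$, and $\gamma$ is transverse to $\D$.
So $D_z\dot z$ tends to a non-zero imaginary number, and
\begin{equation*}
\frac{h\,|\dot z|^2}{\theta(\dot\gamma)^2}=\frac{k\,|\dot z|^2}{2\,(D\,\theta(\dot\gamma))^2}\longrightarrow\frac12 .
\end{equation*}
Therefore $P=\frac16-\frac12=-\frac13$ on every arc of a chain that ends on $\{w=0\}$.
By \eqref{eq-P}, a chain that meets $\{w=0\}$ never enters the open set $\{c<-\frac13\}$.
This set contains the circle $\{z=0\}$.

Apart from convexity, the argument used only that $G(r)=r^2-2r^4+O(r^6)$.
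It therefore applies to $G(r)=r^2-2r^4\chi(r/\delta)$, where $\chi$ is a cut-off function equal to one near zero.
As $\delta\to0$, these domains converge to the ball in $C^3$, so they are strictly convex for small $\delta$.
\end{proof}

\section{LC structures in dimension three} \label{sec-LC}

The drift in Section \ref{sec-drift} arises from the rotation $\dot a=\frac12|a|^2Ja$, and so from the identity $J^2=-1$.
For an LC structure $\D=E\oplus F$, the rotation is replaced by a hyperbolic motion, and the behaviour of chains is different.

In adapted local coordinates $(x,y,p)$, the line field $F$ is spanned by $\del_p$, and $E$ is spanned by $\del_x+p\del_y+f\del_p$ for a function $f(x,y,p)$.
By \cite[Section 6.2]{MFMZ}, one of the two Euler--Lagrange equations for a chain parametrized by $x$ is
\begin{equation} \label{eq-LC}
\ddot y=f+f_p(\dot y-p)+\frac12f_{pp}(\dot y-p)^2+\frac16f_{ppp}(\dot y-p)^3 .
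\end{equation}

\begin{prop}
If an end of a chain of a three-dimensional LC structure converges to a point, then it has finite length.
In other words, such chains never spiral into a point.
\end{prop}

\begin{proof}
Work in adapted coordinates near the limit point.
A chain is transverse to $\D$, so its projection along $F$ to the $(x,y)$-plane is a regular curve.
By \eqref{eq-LC}, the Euclidean curvature $\ddot y/(1+\dot y^2)^{3/2}$ of the projection is bounded wherever $x$ can serve as a parameter.
At the remaining points, the curvature either vanishes or obeys the same bound by continuity.
A plane curve of bounded curvature that converges to a point has finite length.

Chains do not change when $E$ and $F$ are interchanged, so the projection along $E$ has finite length as well.
Since $E\cap F=0$, the two projections together form an immersion.
Hence the chain itself has finite length.
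\end{proof}

\end{document}
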